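\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\dist}{dist}

\title[A Noncommutative Bade--Curtis Theorem]{Dense Banach Subalgebras and Closed Derivations of C$^*$-algebras: A Noncommutative Bade--Curtis Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a homomorphism from a Banach algebra into a von Neumann algebra is surjective whenever its range is norm dense. The same holds for continuous homomorphisms into any SAW$^*$-algebra, and into any C$^*$-algebra that has no complemented copy of $c_0$. It follows that every closable, norm-densely defined derivation of such an algebra is bounded.
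\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section*{Introduction}

Smoothness enters the theory of C$^*$-algebras through dense subalgebras that are complete in a finer topology, the basic example being the domain of a closed derivation \cite{sakai-book}. Every infinite-dimensional separable C$^*$-algebra has proper subalgebras of this kind. Whether a von Neumann algebra or a corona algebra can have one is less clear, if density is understood in the norm topology. Linear structure alone does not decide the matter, for $L^\infty[0,1]$ has proper dense subspaces that are complete in a finer norm. In this paper we show that there are no such subalgebras. More precisely, every continuous homomorphism with dense range from a Banach or Fr\'echet algebra into a C$^*$-algebra $M$ is surjective, provided that $M$ is an SAW$^*$-algebra or has no complemented copy of $c_0$ (Theorem \ref{onto}). We deduce that every closable densely defined derivation of $M$, with values in any Banach bimodule, is bounded (Theorem \ref{closable}). In particular, the norm-closed, norm-densely defined derivations of a von Neumann algebra, of an AW$^*$-algebra, or of the Calkin algebra are all inner.

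The abelian case was settled in 1966 by Bade and Curtis \cite{bade-curtis1966}: if $X$ is a Stonean space, or more generally a compact F-space, then $C(X)$ is the only Banach function algebra that is dense in $C(X)$. The noncommutative F-spaces are Pedersen's SAW$^*$-algebras \cite{pedersen1986}. To our knowledge, the problem of extending the Bade--Curtis theorem to them, or even to all von Neumann algebras, has remained open. The closest noncommutative results that we know of need additional structure. Kallman \cite{kallman1969} and Elliott \cite{elliott1972} treat those derivations of a von Neumann algebra that generate automorphism groups. Cuntz \cite{cuntz1976a} allows arbitrary C$^*$-algebras, but his subalgebras are selfadjoint and already admit the continuous functional calculus. We assume neither an involution nor a functional calculus.

The proof of Bade and Curtis localises the problem at the points of $X$. In place of this we prove a statement about arbitrary C$^*$-algebras (Theorem \ref{orthogonal}): if a dense Banach subalgebra is proper, then some sequence of pairwise orthogonal positive contractions already fails to be uniformly approximable by its bounded sets. The idea of testing a uniformity property on orthogonal elements appears in the work of Cuntz on seminorms \cite{cuntz1976b} and of Pfitzner on weak compactness \cite{pfitzner1994}. Our use of an ideal of finite codimension is modelled on automatic continuity arguments of Bade and Curtis \cite{bade-curtis1960} and Ringrose \cite{ringrose1972}. The use of the F-space property to glue disjointly supported data goes back to \cite{bade-curtis1966,seever1968}. We borrow these methods, but do not use the theorems of those papers.

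Section \S\ref{S:prelim} fixes terminology and lists the standard facts that we need. In Section \S\ref{S:tame} we introduce filtrations of a C$^*$-algebra and a number that measures how well a filtration approximates a bounded set. Section \S\ref{S:orthogonal} carries out the reduction to orthogonal sequences, and Section \S\ref{S:classes} shows that the resulting sequences cannot exist in either of our two classes of algebras. The theorems on homomorphisms, derivations, and bounded generation are collected in Section \S\ref{S:main}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Preliminaries}\label{S:prelim}

Throughout, $M$ is a C$^*$-algebra and $M_1$ is its closed unit ball. Topological terms refer to the norm topology unless we say otherwise, and ideals of $M$ are closed and two-sided. Homomorphisms are complex linear and multiplicative; they need not preserve units or adjoints.

\subsubsection*{Orthogonal sequences}

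An \emph{orthogonal sequence} in $M$ is a sequence $(x_k)$ of positive contractions such that $x_kx_l=0$ for $k\neq l$. We shall often use the fact that if $0\le c\le b$ and $eb=0$, then $ec=0$. We also need the fact that every infinite-dimensional C$^*$-algebra contains a selfadjoint element with infinite spectrum \cite[Exercises 4.6.12--4.6.14]{kadison-ringrose}.

\subsubsection*{SAW$^*$-algebras}

A C$^*$-algebra $M$ is an \emph{SAW$^*$-algebra} if for all positive $a,b\in M$ with $ab=0$ there is a positive contraction $e\in M$ such that
\[
ea\;=\;a\quad\mbox{and}\quad eb\;=\;0\,.
\]
For compact $X$, the algebra $C(X)$ has this property exactly when $X$ is an F-space. Every AW$^*$-algebra, and hence every von Neumann algebra, has it: take for $e$ the support projection of $a$. The property passes to quotients, because $a-b$ lifts to a selfadjoint element whose positive and negative parts lift $a$ and $b$. The corona algebra of every $\sigma$-unital C$^*$-algebra is an SAW$^*$-algebra \cite{pedersen1986}.

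\subsubsection*{Banach and Fr\'echet spaces}

No dual Banach space contains a complemented copy of $c_0$, by Phillips's theorem that $c_0$ is not complemented in $\ell^\infty$ \cite[\S2.5]{albiac-kalton}. Neither does a \emph{Grothendieck space}, that is, a space in whose dual every weak$^*$ null sequence is weakly null.

We use the open mapping theorem in the following form \cite[proof of Theorem 2.11]{rudin}. If $\theta$ is a continuous linear map between Fr\'echet spaces, and if the closure of $\theta(U)$ is a neighbourhood of $0$ for every neighbourhood $U$ of $0$, then $\theta$ is surjective.

A \emph{Fr\'echet algebra} is a complete Hausdorff topological algebra whose topology is defined by an increasing sequence of submultiplicative seminorms. Banach algebras are included.

\subsubsection*{Derivations}

Let $X$ be a Banach $M$-bimodule and $D$ a subalgebra of $M$. A \emph{derivation} $\delta:D\to X$ is a linear map such that $\delta(ab)=a\delta(b)+\delta(a)b$ for all $a,b\in D$. It is \emph{closable} if the closure of its graph in $M\times X$ is again a graph, and in that case the closure is a derivation defined on a subalgebra of $M$. Closable homomorphisms from $D$ into a Banach algebra are defined in the same way, and their closures are homomorphisms.

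%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Filtrations and Tame Sets}\label{S:tame}

The following definition records what we need to know about the balls of a dense Banach subalgebra. Sums and products of sets are formed elementwise.

\begin{definition}
A \emph{filtration} of $M$ is an increasing sequence $(C_n)$ of nonempty, bounded, closed, absolutely convex subsets of $M$ such that:
\begin{enumerate}
\item[{\rm (F1)}] $\bigcup_n C_n$ is dense in $M$;
\item[{\rm (F2)}] for every $n$ there is an $m$ with $C_n+C_n\subset C_m$ and $C_nC_n\subset C_m$.
\end{enumerate}
The filtration is \emph{proper} if no $C_n$ contains $M_1$.
\end{definition}

By (F2) and absolute convexity, every scalar multiple of a set $C_n$ is contained in some $C_m$. For the rest of this section we fix a filtration $(C_n)$ of $M$.

\begin{definition}
For a bounded set $S\subset M$, let
\[
\chi(S)\;=\;\inf\{r>0\,:\,S\subset C_n+rM_1\mbox{ for some }n\}\,.
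\]
The set $S$ is \emph{tame} if $\chi(S)=0$. A bounded sequence is tame if the set of its terms is tame.
\end{definition}

If $\chi(S)>\varepsilon>0$, then for every $k$ there is an $s\in S$ with $\dist(s,C_k)>\varepsilon$. Conversely, a bounded sequence $(s_k)$ with $\dist(s_k,C_k)>\varepsilon$ for all $k$ is not tame.

\begin{lemma}\label{rules}
Let $S,T\subset M$ be bounded and let $a,b\in M$.
\begin{enumerate}
\item $\chi(S\cup T)=\max\{\chi(S),\chi(T)\}$, $\chi(S+T)\le\chi(S)+\chi(T)$, and $\chi(rM_1)\le r$ for all $r\ge0$.
\item Each $C_n$ is tame, and so is each relatively compact subset of $M$.
\item If $S$ and $T$ are tame, then so are $ST$ and all scalar multiples of $S$.
\item $\chi(aSb)\le\|a\|\,\|b\|\,\chi(S)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Statement (1) and the assertion about scalar multiples follow from (F2) and the fact that the sets $C_n$ increase. Statement (2) follows from (F1).

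For products, let $R$ bound the norms of the elements of $S\cup T$ and let $r>0$. Choose $n$ with $S\cup T\subset C_n+rM_1$. If $s\in S$ and $t\in T$ are within $r$ of $c,d\in C_n$ respectively, then $\|st-cd\|\le rR+(R+r)r$. As $C_nC_n$ lies in some $C_m$ and $r$ is arbitrary, $ST$ is tame.

Finally, if $S\subset C_n+rM_1$, then $aSb\subset aC_nb+r\|a\|\,\|b\|\,M_1$. The set $aC_nb$ is tame by (2) and (3), and so (4) follows from (1).
\end{proof}

An approximation that is only moderately good on one corner of $M$ becomes exact on a smaller corner.

\begin{lemma}\label{iteration}
Suppose that $a,e\in M$ satisfy $ae=ea=a$ and $\chi(eM_1e)<1$. Then $aM_1a\subset aC_ma$ for some $m$. In particular, $aM_1a$ is tame.
\end{lemma}

\begin{proof}
Choose $0<r<1$ and $n$ such that $eM_1e\subset C_n+rM_1$. Given $x_0\in M_1$, select recursively $c_j\in C_n$ and $x_{j+1}\in M_1$ with $ex_je=c_j+rx_{j+1}$. Multiplication by $a$ on both sides gives $ax_ja=ac_ja+r\,ax_{j+1}a$. Hence
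\[
ax_0a\;=\;a\Big(\sum_{j=0}^\infty r^jc_j\Big)a\,.
\]
Because $C_n$ is bounded, closed and absolutely convex, the series converges to an element of $(1-r)^{-1}C_n$. This set lies in some $C_m$, and $m$ does not depend on $x_0$.
\end{proof}

\begin{definition}
An ideal $I$ of $M$ is \emph{locally tame} if $aM_1b$ is tame for all $a,b\in I$.
\end{definition}

By Lemma \ref{rules}(1), the function $(a,b)\mapsto\chi(aM_1b)$ is subadditive in each variable and is bounded by $\|a\|\,\|b\|$. It is therefore continuous. Thus, local tameness needs to be checked only for $a$ and $b$ in a set whose linear span is dense in $I$.

\begin{lemma}\label{principal}
If $M$ is unital and $aM_1a$ is tame, then the ideal generated by $a$ is locally tame.
\end{lemma}

\begin{proof}
The elements $xay$, with $x,y\in M$, span a dense subspace of this ideal, and
\[
(xay)\,M_1\,(zaw)\;\subset\;\|y\|\,\|z\|\;x\,(aM_1a)\,w\,,\quad\mbox{for all }x,y,z,w\in M\,.
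\]
The set on the right is tame by Lemma \ref{rules}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Reduction to Orthogonal Sequences}\label{S:orthogonal}

This section is devoted to the following result, in which the C$^*$-algebra is arbitrary.

\begin{theorem}\label{orthogonal}
If $(C_n)$ is a proper filtration of a C$^*$-algebra $M$, then there exist $\varepsilon>0$ and an orthogonal sequence $(x_k)$ in $M$ such that
\[
\dist(x_k,C_k)\;>\;\varepsilon\,,\quad\mbox{for all }k\,.
\]
\end{theorem}

\noindent{\bf Standing Assumption.} In the next three lemmas, $M$ is unital and $(C_n)$ is a filtration of $M$ for which every orthogonal sequence is tame.

\vskip 4pt
This assumption has the following consequence:
\begin{equation}\label{blocks}
\mbox{if $(r_k)$ is orthogonal, then every bounded sequence $z_k\in r_kMr_k$ is tame.}
\end{equation}
Indeed, the positive and negative parts of the real and imaginary parts of $z_k$ lie in the C$^*$-algebra $\overline{r_kMr_k}$. Therefore $(z_k)$ is a linear combination of four orthogonal sequences.

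\begin{lemma}\label{hump}
Let $K$ be an ideal of $M$, let $S\subset K$ be bounded, and let $\varepsilon>0$. Then there is a positive contraction $f\in M$ such that $1-f\in K$ and $\chi(fSf)\le\varepsilon$.
\end{lemma}

\begin{proof}
Suppose that there is no such $f$. For $\eta>0$, let $g_\eta$ be the continuous function that is $0$ on $[0,\eta]$, is $1$ on $[2\eta,\infty)$, and is affine on $[\eta,2\eta]$. Note that $g_{\eta/2}\,g_\eta=g_\eta$. Fix $\eta$ so small that $2\sqrt{2\eta}<\varepsilon/2$.

We construct recursively positive contractions $f_k$, $r_k$ and elements $y_k\in f_kSf_k$ such that:
\begin{enumerate}
\item[{(a)}] $1-f_k\in K$, and $f_kr_j=0$ for all $j<k$;
\item[{(b)}] $r_kr_j=0$ for all $j<k$;
\item[{(c)}] $\dist(r_ky_kr_k,C_k)>\varepsilon/2$.
\end{enumerate}
Let $f_1=1$. Assume that the first $k-1$ stages are complete and that $f_k$ satisfies (a). Then $\chi(f_kSf_k)>\varepsilon$, and so there is a $y_k\in f_kSf_k$ with $\dist(y_k,C_k)>\varepsilon$. Put
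\[
h\;=\;y_k^*y_k+y_ky_k^*\,,\qquad r_k\;=\;g_\eta(h)\,,\qquad q\;=\;g_{\eta/2}(h)\,.
\]
These elements belong to $K$, and $qr_k=r_k$. For $j<k$, condition (a) gives $y_kr_j=y_k^*r_j=0$. Hence $hr_j=0$, and therefore $r_kr_j=qr_j=0$. This proves (b).

Since $y_ky_k^*\le h$, we have
\[
\|(1-r_k)y_k\|^2\;\le\;\|(1-r_k)h(1-r_k)\|\;\le\;2\eta\,,
\]
and likewise $\|y_k(1-r_k)\|^2\le2\eta$. Thus $\|y_k-r_ky_kr_k\|<\varepsilon/2$, which proves (c).

Now let $f_{k+1}=(1-q)f_k(1-q)$. This is a positive contraction with $1-f_{k+1}\in K$. We have $f_{k+1}r_k=0$ because $(1-q)r_k=0$, and $f_{k+1}r_j=(1-q)f_kr_j=0$ for $j<k$. Hence $f_{k+1}$ satisfies (a), and the recursion continues.

By (b) and \eqref{blocks}, the bounded sequence $(r_ky_kr_k)$ is tame. This contradicts (c).
\end{proof}

\begin{lemma}\label{largest}
There is a largest locally tame ideal $J$ of $M$.
\end{lemma}

\begin{proof}
Let $I$ and $I'$ be locally tame ideals, and let $a\in I$ and $b\in I'$. The set $S=aM_1b$ is contained in $K=I\cap I'$. Given $\varepsilon>0$, choose $f$ as in Lemma \ref{hump} and put $c=1-f\in K$. Every $s\in M$ satisfies $s=fsf+cs+fsc$, and so
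\[
S\;\subset\;fSf\,+\,(ca)M_1b\,+\,(fa)M_1(bc)\,.
\]
The second summand is tame because $ca,b\in I'$, and the third is tame because $fa,bc\in I$. Hence $\chi(S)\le\varepsilon$. As $\varepsilon$ is arbitrary, $aM_1b$ is tame. Interchanging $I$ and $I'$ shows that $bM_1a$ is tame as well. Therefore $I+I'$ is locally tame.

The locally tame ideals thus form an upward directed family, which contains the zero ideal. By the continuity of $(a,b)\mapsto\chi(aM_1b)$, the closure of their union is locally tame.
\end{proof}

\begin{lemma}\label{lower}
Let $J$ be the ideal of Lemma \ref{largest}. For every positive $f\in M$,
\[
\|f+J\|^2\;\le\;\chi(fM_1f)\,,
\]
where the norm on the left is that of $M/J$.
\end{lemma}

\begin{proof}
Let $t>0$ satisfy $\chi(fM_1f)<t^2$. Define $v(s)=1/\max\{s,t\}$ for $s\ge0$, and put
\[
e\;=\;v(f)f\quad\mbox{and}\quad a\;=\;(f-t)_+\,.
\]
Then $ae=ea=a$. Since $\|v(f)\|\le1/t$, Lemma \ref{rules}(4) gives
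\[
\chi(eM_1e)\;\le\;t^{-2}\,\chi(fM_1f)\;<\;1\,.
\]
By Lemmas \ref{iteration} and \ref{principal}, the element $a$ generates a locally tame ideal. Hence $(f-t)_+\in J$, which means that $\|f+J\|\le t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{orthogonal}]
We first show that a filtration satisfying the standing assumption is not proper. Let $J$ be the largest locally tame ideal.

Suppose that $M/J$ is infinite-dimensional. Then there is a selfadjoint $h\in M$ whose image in $M/J$ has infinite spectrum $\Sigma$. Choose continuous functions $\varphi_k:\mathbb R\to[0,1]$ with pairwise disjoint supports, each taking the value $1$ at some point of $\Sigma$. The elements $f_k=\varphi_k(h)$ form an orthogonal sequence, and $\|f_k+J\|=1$. By Lemma \ref{lower} there are $z_k\in f_kM_1f_k$ with $\dist(z_k,C_k)>1/2$, contrary to \eqref{blocks}. Hence $M/J$ is finite-dimensional.

Let $\sigma:M/J\to M$ be a linear right inverse of the quotient map, and put
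\[
T\;=\;\{\sigma(x+J)\,:\,x\in M_1\}\,,\qquad S\;=\;\{x-\sigma(x+J)\,:\,x\in M_1\}\,.
\]
Then $T$ is relatively compact, $S$ is a bounded subset of $J$, and $M_1\subset S+T$. Lemma \ref{hump} provides a positive contraction $f$ with $1-f\in J$ and $\chi(fSf)\le1/2$. By Lemma \ref{lower},
\[
\|1+J\|^2\;=\;\|f+J\|^2\;\le\;\chi(fM_1f)\;\le\;\chi(fSf)+\chi(fTf)\;\le\;1/2\,.
\]
Therefore $1\in J$, and so $M_1$ is tame. Lemma \ref{iteration}, with $a=e=1$, now shows that $M_1\subset C_m$ for some $m$.

Next, suppose that $M$ is nonunital and that every orthogonal sequence in $M$ is tame. The sets $\tilde C_n=C_n+\{\lambda1:|\lambda|\le n\}$ form a filtration of the unitisation $\tilde M$. An orthogonal sequence in $\tilde M$ has at most one term outside $M$, and so it is tame for $(\tilde C_n)$. By the unital case, some $\tilde C_m$ contains the unit ball of $\tilde M$. Hence $M_1\subset\tilde C_m\cap M=C_m$.

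Thus, if $(C_n)$ is proper, there are an orthogonal sequence $(w_j)$ in $M$ and an $\varepsilon>0$ with $\chi(\{w_j:j\ge1\})>\varepsilon$. By Lemma \ref{rules}, deleting finitely many terms does not change this value of $\chi$. We can therefore choose $j_1<j_2<\cdots$ with $\dist(w_{j_k},C_k)>\varepsilon$, and we put $x_k=w_{j_k}$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{C$^*$-Algebras Without Proper Filtrations}\label{S:classes}

We now exclude the sequence of Theorem \ref{orthogonal} in two independent ways. The first uses the Banach space structure of $M$, and the second uses the SAW$^*$ property.

\begin{proposition}\label{c0}
If $M$ has a proper filtration, then $M$ contains an orthogonal sequence whose closed linear span is a complemented copy of $c_0$.
\end{proposition}

\begin{proof}
Let $(x_k)$ and $\varepsilon$ be as in Theorem \ref{orthogonal}. By the Hahn--Banach theorem there are $\phi_k\in M^*$ with $\|\phi_k\|\le1$ and
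\[
|\phi_k(x_k)|\;>\;\varepsilon+\sup_{c\in C_k}|\phi_k(c)|\,.
\]
In particular, $|\phi_k|\le1$ on $C_k$. If $d\in\bigcup_nC_n$ and $\lambda>0$, then $\lambda d\in C_k$ for all large $k$, and so $\limsup_k|\phi_k(d)|\le1/\lambda$. By (F1), the sequence $(\phi_k)$ is weak$^*$ null.

By orthogonality, $\|\sum_k\alpha_kx_k\|\le\max_k|\alpha_k|$ for every finite scalar sequence $(\alpha_k)$. Hence $\sum_k|\phi_j(x_k)|\le1$ for each $j$. Thus $\phi_j(x_k)\to0$ when either index tends to infinity and the other is fixed. After passing to a subsequence of the pairs $(x_k,\phi_k)$, we may assume that
\[
|\phi_j(x_k)|\;\le\;\varepsilon\,4^{-\max\{j,k\}}\,,\quad\mbox{for }j\ne k\,.
\]
Then $\sum_{k\neq j}|\phi_j(x_k)|\le\varepsilon j4^{-j}\le\varepsilon/4$ for every $j$.

Define contractions $U:c_0\to M$ and $V:M\to c_0$ by
\[
U\alpha\;=\;\sum_k\alpha_kx_k\quad\mbox{and}\quad Vx\;=\;(\phi_j(x))_j\,.
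\]
The operator $VU$ is the sum of a diagonal operator, whose entries have modulus greater than $\varepsilon$, and an operator of norm at most $\varepsilon/4$. Hence $VU$ is invertible. Therefore $U$ is an isomorphism onto the closed span of the $x_k$, and $U(VU)^{-1}V$ is a projection onto this span.
\end{proof}

In an SAW$^*$-algebra we cannot form strong sums of orthogonal sequences. The next two lemmas provide an adequate substitute. If $M$ is nonunital, expressions involving scalars are formed in its unitisation.

\begin{lemma}\label{units}
If $(h_i)$ is an orthogonal sequence in an SAW$^*$-algebra $M$, then there is an orthogonal sequence $(e_i)$ in $M$ such that $e_ih_i=h_i$ for all $i$.
\end{lemma}

\begin{proof}
Assume that pairwise orthogonal positive contractions $e_1,\dots,e_{i-1}$ have been found with $e_jh_j=h_j$ and $e_jh_l=0$ for all $l>j$. The positive element
\[
b\;=\;\sum_{j<i}e_j\,+\,\sum_{l>i}2^{-l}h_l
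\]
satisfies $h_ib=0$. Choose a positive contraction $e_i$ with $e_ih_i=h_i$ and $e_ib=0$. Then $e_i$ annihilates every summand of $b$, and the recursion continues.
\end{proof}

\begin{lemma}\label{glue}
Let $(e_i)$ be an orthogonal sequence in an SAW$^*$-algebra $M$, and let $y_i\in M$ be positive contractions with $e_iy_i=y_i$. For every $\eta>0$ there is a positive contraction $y\in M$ such that
\[
\|ye_i-y_i\|\;\le\;\eta\,,\quad\mbox{for all }i\,.
\]
\end{lemma}

\begin{proof}
Taking adjoints shows that $y_ie_i=y_i=e_iy_i$. Hence $y_ie_l=0$ for $l\neq i$. Fix $m\in\mathbb N$ with $m^{-1}+m^{-1/2}\le\eta$, and for $1\le j\le m$ put
\[
a_j\;=\;\sum_i2^{-i}\,(y_i-j/m)_+\,,\qquad b_j\;=\;\sum_i2^{-i}\,e_i\,(j/m-y_i)_+\,.
\]
These are sums of positive elements of $M$, and $a_jb_j=0$. Choose positive contractions $u_j\in M$ with $u_ja_j=a_j$ and $u_jb_j=0$, and let $y=\frac1m\sum_{j=1}^mu_j$.

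Represent $M$ faithfully on a Hilbert space and fix $i$. Let $P_j$, $Q_j$, and $R_j$ be the spectral projections of $y_i$ for the sets $(j/m,1]$, $\{j/m\}$, and $[0,j/m)$. The relation $(1-u_j)a_j=0$ gives $(1-u_j)(y_i-j/m)_+=0$, and so $u_jP_j=P_j$. Similarly, $u_jb_j=0$ gives $u_je_iR_j=0$. Moreover, $e_iP_j=P_j$ and $e_iQ_j=Q_j$, because $e_iy_i=y_i$ and $j\ge1$. Therefore $u_je_i=P_j+u_jQ_j$, and
\[
ye_i-y_i\;=\;\Big(\frac1m\sum_{j=1}^mP_j-y_i\Big)\,+\,\frac1m\sum_{j=1}^mu_jQ_j\,.
\]
The first term has norm at most $1/m$ by the spectral theorem. As the projections $Q_j$ are pairwise orthogonal,
\[
\Big\|\sum_{j=1}^mu_jQ_j\Big\|^2\;=\;\Big\|\sum_{j=1}^mu_jQ_ju_j\Big\|\;\le\;m\,.
\]
Hence $\|ye_i-y_i\|\le m^{-1}+m^{-1/2}\le\eta$.
\end{proof}

\begin{proposition}\label{saw}
An SAW$^*$-algebra has no proper filtration.
\end{proposition}

\begin{proof}
Suppose that $(C_n)$ is a proper filtration of an SAW$^*$-algebra $M$, and let $(x_k)$ and $\varepsilon$ be as in Theorem \ref{orthogonal}. Note that $\varepsilon<1$, and put $\eta=\varepsilon/5$.

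Partition $\mathbb N$ into infinitely many infinite sets $N_1,N_2,\dots$, and apply Lemma \ref{units} to the elements $h_i=\sum_{k\in N_i}2^{-k}x_k$. We obtain an orthogonal sequence $(e_i)$ such that $e_ix_k=x_k$ for all $k\in N_i$. For each $i$, choose $d_i\in\bigcup_nC_n$ with $\|d_i-e_i\|\le\eta$. Because $N_i$ is infinite, (F2) allows us to choose $k_i\in N_i$ so large that
\[
C_i\,d_i\;\subset\;C_{k_i}\,.
\]

By Lemma \ref{glue} there is a positive contraction $y\in M$ with $\|ye_i-x_{k_i}\|\le\eta$ for all $i$. By (F1) there are an index $i$ and an element $d\in C_i$ with $\|d-y\|\le\eta$. For this $i$ we have $dd_i\in C_{k_i}$ and
\[
\|dd_i-x_{k_i}\|\;\le\;\|d\|\,\|d_i-e_i\|+\|d-y\|+\|ye_i-x_{k_i}\|\;\le\;(1+\eta)\eta+2\eta\;<\;\varepsilon\,.
\]
This contradicts $\dist(x_{k_i},C_{k_i})>\varepsilon$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Main Results}\label{S:main}

The theorems below apply to all von Neumann algebras, all AW$^*$-algebras and their quotients, the corona algebras of $\sigma$-unital C$^*$-algebras, and all C$^*$-algebras that are Grothendieck spaces.

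\subsection{Homomorphisms with dense range}

Our first main result contains the theorem of Bade and Curtis quoted in the Introduction.

\begin{theorem}\label{onto}
Let $M$ be an SAW$^*$-algebra, or a C$^*$-algebra with no complemented copy of $c_0$. If $A$ is a Fr\'echet algebra and $\theta:A\to M$ is a continuous homomorphism with dense range, then $\theta(A)=M$.
\end{theorem}

\begin{proof}
The algebra $A$ has a base of neighbourhoods of $0$ consisting of absolutely convex sets $U$ such that $UU\subset U$ and $\theta(U)$ is bounded. For each such $U$, the sets
\[
C_n\;=\;\overline{\theta(nU)}
\]
form a filtration of $M$. Indeed, their union contains $\theta(A)$, while $C_n+C_n\subset C_{2n}$ and $C_nC_n\subset C_{n^2}$. By Propositions \ref{c0} and \ref{saw}, some $C_n$ contains $M_1$. Hence $\overline{\theta(U)}$ is a neighbourhood of $0$. The open mapping theorem now shows that $\theta$ is surjective.
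\end{proof}

When $M$ has enough projections, a classical argument (see \cite[Chapter 5]{dales-book}) makes the continuity assumption unnecessary.

\begin{corollary}\label{aw}
Let $M$ be a von Neumann algebra or, more generally, a quotient of an AW$^*$-algebra. Every homomorphism $\theta$ with dense range from a Banach algebra $A$ into $M$ is continuous and surjective.
\end{corollary}

\begin{proof}
Let $\mathfrak S$ be the set of all limits $\lim_n\theta(a_n)$ with $a_n\to0$ in $A$. It is a closed subspace of $M$, and it is an ideal because $\theta(A)$ is dense. Every ideal of an AW$^*$-algebra is generated by its projections, so the same is true in $M$. Thus, if $\mathfrak S\neq\{0\}$, then $\mathfrak S$ contains a nonzero projection $p=\lim_n\theta(a_n)$, where $a_n\to0$.

The Riesz idempotents of $\theta(a_n)$ for the circle $|z-1|=1/2$ converge to $p$. However, they vanish for large $n$, because the spectral radius of $\theta(a_n)$ is at most $\|a_n\|$. Hence $\mathfrak S=\{0\}$, and $\theta$ is continuous by the closed graph theorem. Now apply Theorem \ref{onto}.
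\end{proof}

Multiplicativity cannot be dropped from Theorem \ref{onto}. By Khintchine's inequality, the map $Q$ that sends an element of $L^\infty[0,1]$ to its sequence of Rademacher coefficients is a surjection onto $\ell^2$. Therefore $Q^{-1}(\ell^1)$ is a proper dense subspace of $L^\infty[0,1]$, and it is complete in the norm $\|x\|+\|Qx\|_1$.

Some hypothesis on $M$ is needed too. If $M$ is separable and infinite-dimensional, choose a compact set $S\subset\frac12M_1$ with dense linear span. The set of all finite products of elements of $S$ is relatively compact. Hence the natural homomorphism into $M$ from the $\ell^1$-algebra of the free semigroup on $S$ is a compact operator. Its range is dense and is not all of $M$.

\subsection{Closed derivations}

\begin{theorem}\label{closable}
Let $M$ be an SAW$^*$-algebra, or a C$^*$-algebra with no complemented copy of $c_0$, and let $D$ be a dense subalgebra of $M$. Then:
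\begin{enumerate}
\item every closable derivation from $D$ into a Banach $M$-bimodule is bounded; and
\item every closable homomorphism from $D$ into a Banach algebra is bounded.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\delta$ be the closure of the derivation and let $A$ be its domain. If $\kappa\ge1$ bounds the norms of the two module actions, then $\kappa(\|a\|+\|\delta(a)\|)$ is a complete submultiplicative norm on $A$. Theorem \ref{onto}, applied to the inclusion of $A$ into $M$, gives $A=M$. Thus $\delta$ is bounded, by the closed graph theorem. For a closed homomorphism $\pi$, argue in the same way with the norm $\max\{\|a\|,\|\pi(a)\|\}$.
\end{proof}

Every bounded derivation of an AW$^*$-algebra into itself is inner \cite{olesen1974}, and so is every bounded derivation of a simple unital C$^*$-algebra \cite{sakai1968}. Thus:

\begin{corollary}
Let $M$ be a von Neumann algebra, an AW$^*$-algebra, or the Calkin algebra of a separable Hilbert space. If $D$ is a norm-dense subalgebra of $M$ and $\delta:D\to M$ is a norm-closable derivation, then there is an $h\in M$ such that $\delta(a)=ha-ah$ for all $a\in D$.
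\end{corollary}

Statement (1) of the next corollary was known for automorphism groups of von Neumann algebras \cite{elliott1972,kallman1969}. Statement (2) is a uniform boundedness principle that needs to be checked only on generators.

\begin{corollary}
Let $M$ be as in Theorem \ref{closable}.
\begin{enumerate}
\item Every strongly continuous one-parameter semigroup of bounded endomorphisms of $M$ is continuous in the operator norm.
\item Let $\pi_i:M\to B_i$ be a family of bounded homomorphisms into Banach algebras. If $\sup_i\|\pi_i(x)\|<\infty$ for each $x$ in a set that generates a dense subalgebra of $M$, then $\sup_i\|\pi_i\|<\infty$.
\end{enumerate}
\end{corollary}

\begin{proof}
The generator of the semigroup in (1) is a closed densely defined derivation, and so it is bounded. In (2), the elements $x$ with $\sup_i\|\pi_i(x)\|<\infty$ form a dense subalgebra of $M$. On this subalgebra, $x\mapsto(\pi_i(x))_i$ is a closed homomorphism into the $\ell^\infty$-direct sum of the $B_i$. It is therefore bounded, and its norm dominates every $\|\pi_i\|$.
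\end{proof}

\subsection{Bounded generation}

The absence of proper filtrations also says that every way of generating $M$ as a Banach algebra succeeds after boundedly many multiplications. This is an analogue, for norm-dense generation, of the property that Bergman found for infinite symmetric groups \cite{bergman2006} and that Dowerk proved for the unitary groups of II$_1$ factors and of properly infinite von Neumann algebras \cite{dowerk2020}. The last assertion below has a Boolean predecessor in \cite{schachermayer1982}.

\begin{theorem}
Let $M$ be an SAW$^*$-algebra, or a C$^*$-algebra with no complemented copy of $c_0$. Let $S_1\subset S_2\subset\cdots$ be nonempty bounded subsets of $M$ whose union generates a dense subalgebra, and let $W_n$ be the closed absolutely convex hull of all products of between $1$ and $n$ elements of $S_n$. Then $M_1\subset nW_n$ for some $n$. In particular, $M$ is not the closure of the union of a strictly increasing sequence of closed subalgebras.
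\end{theorem}

\begin{proof}
We have $W_nW_n\subset W_{2n}$, and the union of the sets $C_n=nW_n$ contains the algebra generated by $\bigcup_nS_n$. Hence $(C_n)$ is a filtration of $M$, and it is not proper by Propositions \ref{c0} and \ref{saw}. For the last assertion, let $S_n$ be the unit ball of the $n$-th subalgebra. Then $W_n=S_n$, and so one of the subalgebras is equal to $M$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\begin{thebibliography}{99}

\bibitem{albiac-kalton}
F.~Albiac and N.~J. Kalton.
\emph{Topics in Banach Space Theory}.
Springer, New York, 2006.

\bibitem{bade-curtis1960}
W.~G. Bade and P.~C. Curtis, Jr.
Homomorphisms of commutative Banach algebras.
\emph{Amer. J. Math.}, 82:589--608, 1960.

\bibitem{bade-curtis1966}
W.~G. Bade and P.~C. Curtis, Jr.
Embedding theorems for commutative Banach algebras.
\emph{Pacific J. Math.}, 18:391--409, 1966.

\bibitem{bergman2006}
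G.~M. Bergman.
Generating infinite symmetric groups.
\emph{Bull. London Math. Soc.}, 38:429--440, 2006.

\bibitem{cuntz1976a}
J.~Cuntz.
Locally C$^*$-equivalent algebras.
\emph{J. Funct. Anal.}, 23:95--106, 1976.

\bibitem{cuntz1976b}
J.~Cuntz.
On the continuity of semi-norms on operator algebras.
\emph{Math. Ann.}, 220:171--183, 1976.

\bibitem{dales-book}
H.~G. Dales.
\emph{Banach Algebras and Automatic Continuity}.
Clarendon Press, Oxford, 2000.

\bibitem{dowerk2020}
P.~A. Dowerk.
Strong uncountable cofinality for unitary groups of von Neumann algebras.
\emph{Forum Math.}, 32, 2020.

\bibitem{elliott1972}
G.~A. Elliott.
Convergence of automorphisms in certain C$^*$-algebras.
\emph{J. Funct. Anal.}, 11:204--206, 1972.

\bibitem{kadison-ringrose}
R.~V. Kadison and J.~R. Ringrose.
\emph{Fundamentals of the Theory of Operator Algebras, Vol.~I}.
Academic Press, New York, 1983.

\bibitem{kallman1969}
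R.~R. Kallman.
Unitary groups and automorphisms of operator algebras.
\emph{Amer. J. Math.}, 91:785--806, 1969.

\bibitem{olesen1974}
D.~Olesen.
Derivations of AW$^*$-algebras are inner.
\emph{Pacific J. Math.}, 53:555--561, 1974.

\bibitem{pedersen1986}
G.~K. Pedersen.
SAW$^*$-algebras and corona C$^*$-algebras, contributions to non-commutative topology.
\emph{J. Operator Theory}, 15:15--32, 1986.

\bibitem{pfitzner1994}
H.~Pfitzner.
Weak compactness in the dual of a C$^*$-algebra is determined commutatively.
\emph{Math. Ann.}, 298:349--371, 1994.

\bibitem{ringrose1972}
J.~R. Ringrose.
Automatic continuity of derivations of operator algebras.
\emph{J. London Math. Soc. (2)}, 5:432--438, 1972.

\bibitem{rudin}
W.~Rudin.
\emph{Functional Analysis}.
McGraw-Hill, New York, second edition, 1991.

\bibitem{sakai1968}
S.~Sakai.
Derivations of simple C$^*$-algebras.
\emph{J. Funct. Anal.}, 2:202--206, 1968.

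\bibitem{sakai-book}
S.~Sakai.
\emph{Operator Algebras in Dynamical Systems}.
Cambridge University Press, Cambridge, 1991.

\bibitem{schachermayer1982}
W.~Schachermayer.
On some classical measure-theoretic theorems for non-sigma-complete Boolean algebras.
\emph{Dissertationes Math.}, 214, 1982.

\bibitem{seever1968}
G.~L. Seever.
Measures on F-spaces.
\emph{Trans. Amer. Math. Soc.}, 133:267--280, 1968.

\end{thebibliography}

\end{document}
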